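\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Fixed points in cones and growth of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a locally compact group has Monod's fixed-point property for cones if and only if it has subexponential growth. The necessity of the growth condition was open already for finitely generated groups. We turn unbounded invariant integrals into finite averages by a Hahn--Banach argument, show that the size of these averages admits a uniform bound, and deduce a growth estimate from this bound. For discrete groups, we also characterize subexponential growth by convex hulls of orbits in $\ell^\infty(G)$ and by invariant unbounded traces on C*-algebras.
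\end{abstract}
\maketitle

\section{Introduction}
Amenability can be recognized either from actions on convex sets or by counting. By theorems of Day and F{\o}lner (\cite{day61, folner}), the following properties of a discrete group $G$ are equivalent:
\begin{enumerate}[(1)]
\item
every action of $G$ by affine homeomorphisms on a nonempty compact convex subset of a locally convex space has a fixed point,
\item
for every finite $S\subseteq G$ and $\epsilon>0$ there is a finite $X\subseteq G$ with $|SX\setminus X|<\epsilon|X|$.
\end{enumerate}
Property (1) produces invariant probability measures and invariant tracial states. To produce invariant Radon measures or unbounded traces, one has to work with cones. Monod introduced in \cite{monod} the corresponding version of (1), which we now recall. Our purpose is to identify the counting condition that goes with it.

Let $G$ be a locally compact group and $V$ a real Hausdorff locally convex space with dual $V'$. Suppose that $G$ acts on $V$ by continuous linear maps, with continuous orbit maps, preserving a weakly complete convex cone $C$ such that $C\cap -C=\{0\}$. Consider two conditions:
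\begin{enumerate}
\item[(B)]
some nonzero vector in $C$ has a bounded orbit,
\item[(D)]
there is $\xi_0\in V'$, nonnegative on $C$, such that for each $\xi\in V'$ there are $g_1,\dots,g_n\in G$ with $|\xi(v)|\leq \sum_{i=1}^n\xi_0(g_iv)$ for all $v\in C$.
\end{enumerate}
In the terminology of \cite{monod}, the action is then locally bounded and of cobounded type. The group has the \emph{fixed-point property for cones} if every such action satisfying (B) and (D) fixes a nonzero vector of $C$. It has \emph{subexponential growth} if $\mu(K^n)^{1/n}\to 1$ for every compact neighbourhood $K$ of the identity, where $\mu$ is a left Haar measure. Our main result is the following:

\begin{theorem}\label{mainthm}
Let $G$ be a locally compact group. The following are equivalent:
\begin{enumerate}[(i)]
\item
$G$ has the fixed-point property for cones,
\item
$G$ has subexponential growth.
\end{enumerate}
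\end{theorem}

The implication (ii)$\Rightarrow$(i) is known. It is in \cite{monod} for discrete groups, and it goes back to work of Rosenblatt and Jenkins (\cite{rosenblatt74, jenkins}); see \cite{schiavo} for topological groups. Monod also showed that a discrete group satisfying (i) is supramenable, i.e., has no nonempty paradoxical subset. Thus, for discrete groups,
\begin{equation}\label{classes}
\text{subexponential growth}\ \Longrightarrow\ \text{fixed-point property for cones}\ \Longrightarrow\ \text{supramenable}.
\end{equation}
Whether these implications can be reversed was left open in \cite{monod} (see also \cite{rordam}). As far as we know, the failure of (i) for a finitely generated group of exponential growth had been established only for groups that are not supramenable. These are the groups containing an injective Lipschitz image of a binary tree (\cite{kmr}). Theorem \ref{mainthm} reverses the first implication in \eqref{classes} without producing such a tree. It does not decide the second implication, which now becomes equivalent to Rosenblatt's question whether supramenable groups have subexponential growth.

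The plan of the proof has a parallel in the work of Ng, Robert and Skoufranis on convex hulls of unitary orbits (\cite{nrs}). They use Day's Hahn--Banach argument to pass from information on possibly unbounded traces to finite averages. They then bound the number of terms in these averages by assembling a sequence of counterexamples into a single element, to which the qualitative result applies. We take the same two steps with invariant integrals in place of traces. To state the outcome, write $(gu)(x)=u(g^{-1}x)$ and $\langle u,f\rangle=\sum_x u(x)f(x)$ for functions on $G$.

\begin{theorem}\label{uniformthm}
Let $G$ be a discrete group with the fixed-point property for cones. For every finite $S\subseteq G$ and $\epsilon>0$ there exists $N\in\N$ with the following property. For each $f\colon G\to[0,1]$ with $f(e)=1$ there is $u\colon G\to[0,\infty)$ such that
\begin{equation}\label{uniformconds}
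|\supp u|\leq N,\qquad \|u\|_1\leq N,\qquad \langle u,f\rangle=1,\qquad \sum_{s\in S}\langle |su-u|,f\rangle<\epsilon.
\end{equation}
\end{theorem}

If $N$ is allowed to depend on $f$, this is a weighted Reiter condition of the kind considered in \cite{rosenblatt73, monod}. It is the independence from $f$ that controls growth. Testing \eqref{uniformconds} on a weight carried by a spanning tree of the ball $S^n$, where $e\in S$, we obtain $|S^n|\leq \epsilon^{-1}N(1+2\epsilon)^{n+1}$. The use of weighted spanning trees to detect growth comes from Lyons (\cite{lyons}), who built on work of Furstenberg (\cite{furstenberg}); see Remark \ref{lyonsremark}.

Two applications follow. First, the fixed-point property for cones is preserved by direct products of two groups, which was also left open in \cite{monod}. Second, a discrete group has subexponential growth precisely when, for all its actions on unital C*-algebras, every projection detected by a tracial state normalizes an invariant trace (Theorem \ref{equivalences}).

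Section \ref{prelims} introduces invariant integrals and proves the known half of Theorem \ref{mainthm}. Section \ref{discrete} contains the proofs of Theorem \ref{uniformthm} and of the discrete case of Theorem \ref{mainthm}. The general case is treated in Section \ref{general}. The applications to convex hulls and traces are in Section \ref{traces}.

\section{Preliminaries on cones and invariant integrals}\label{prelims}
Functions on groups are real valued throughout, and translates are left translates unless stated otherwise. Let $G$ be a group and let $f\in\ell^\infty(G)$ be nonnegative and nonzero. Set
\[
\ell^\infty(G,f)=\Big\{\phi\colon G\to\R\ \Big|\ |\phi|\leq \sum_{i=1}^n g_if\text{ for some }g_1,\dots,g_n\in G\Big\},
\]
where the $g_i$ need not be distinct. This is a translation invariant vector lattice and an ideal of $\ell^\infty(G)$. An \emph{invariant integral for $f$} is a positive, translation invariant, linear functional $I$ on $\ell^\infty(G,f)$ with $I(f)=1$. It need not be bounded in the supremum norm. These definitions make no reference to a topology on $G$.

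The next lemma is the standard way of applying the fixed-point property (cf.\ \cite{monod}).

\begin{lemma}\label{functional}
Let $G$ be a locally compact group with the fixed-point property for cones. Let $E$ be a translation invariant vector space of bounded functions on $G$, and let $F\in E$ be nonnegative and nonzero. Suppose that for each $\phi\in E$:
\begin{enumerate}[(a)]
\item
$|\phi|$ is bounded by a finite sum of translates of $F$,
\item
there is $\Phi\in E$ such that, for every $\epsilon>0$, we have $|g\phi-\phi|\leq\epsilon\Phi$ for all $g$ in some neighbourhood of $e$.
\end{enumerate}
Then $E$ has a positive invariant linear functional $J$ with $J(F)=1$. In particular, if $G$ is discrete then every nonzero $f\in\ell^\infty(G)_+$ has an invariant integral.
\end{lemma}
\begin{proof}
Let $C$ be the cone of positive linear functionals on $E$. Give $V=C-C$ the topology of pointwise convergence on $E$. The point evaluations lie in $C$ and separate $E$, so $V'=E$. The cone $C$ is closed in the algebraic dual of $E$, hence weakly complete. By (a), $C\cap -C=\{0\}$.

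Let $G$ act by $(gJ)(\phi)=J(g^{-1}\phi)$. The orbit maps are continuous by (b). Evaluation at a point where $F>0$ has a bounded orbit, so (B) holds. By (a), condition (D) holds with $\xi_0=F$. Hence there is a nonzero invariant $J\in C$. By (a) we have $J(F)>0$, and we normalize. For the last assertion take $E=\ell^\infty(G,f)$ and $F=f$; condition (b) is automatic for discrete $G$.
\end{proof}

For completeness we include the known implication of Theorem \ref{mainthm}.

\begin{proposition}[cf.\ \cite{jenkins, monod}]\label{easyimplication}
A locally compact group of subexponential growth has the fixed-point property for cones.
\end{proposition}
\begin{proof}
Consider an action satisfying (B) and (D). Let $P\subseteq V'$ be the set of functionals that are nonnegative on $C$. By (D), $P$ spans $V'$. Since $C$ is weakly complete, it is closed in the algebraic dual of $V'$. By the bipolar theorem, every linear functional on $V'$ that is nonnegative on $P$ is therefore given by a vector of $C$.

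Let $v\in C$ be nonzero with bounded orbit. By (D), after translating $v$ we may assume that $\xi_0(v)>0$. Let $K$ be a compact symmetric neighbourhood of $e$ and let $0<r<1$. Put $w(g)=r^n$ if $n\geq0$ is least such that $g\in K^n$, and $w(g)=0$ if there is no such $n$. The growth assumption makes $w$ integrable, and $rw\leq sw\leq r^{-1}w$ for $s\in K$. Define $y=y_{K,r}\in C$ by
\[
\xi(y)=c\int_G w(g)\xi(gv)\,d\mu(g)\qquad(\xi\in V'),
\]
where $c>0$ is chosen so that $\xi_0(y)=1$. Then
\begin{equation}\label{almostfixed}
r\xi(y)\leq \xi(sy)\leq r^{-1}\xi(y)\qquad(s\in K,\ \xi\in P).
\end{equation}
If $\xi\in V'$ and $g_1,\dots,g_n$ are as in (D), then $|\xi(y)|\leq n/r$ as soon as $K$ contains all the $g_i$. Thus, as $K$ increases to $G$ and $r\to1$, a subnet of $(y_{K,r})$ converges pointwise on $V'$. Its limit $y_\infty$ lies in $C$ and satisfies $\xi_0(y_\infty)=1$. By \eqref{almostfixed}, it is fixed by $G$.
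\end{proof}

We now replace an invariant integral by a finite sum. This is Day's argument (\cite{day57}), in the weighted form found in \cite{rosenblatt73, monod}.

\begin{lemma}\label{day}
Let $G$ be a group and suppose that $f\in\ell^\infty(G)_+$ has an invariant integral. Let $S\subseteq G$ be finite and $\epsilon>0$. Then there is a finitely supported $u\geq0$ such that
\[
\langle u,f\rangle=1\quad\text{and}\quad\sum_{s\in S}\langle|su-u|,f\rangle<\epsilon.
\]
\end{lemma}
\begin{proof}
Let $D$ be the convex set of finitely supported $u\geq 0$ with $\langle u,f\rangle=1$. Suppose that the conclusion fails. Then the convex set
\[
\{(f\cdot(su-u))_{s\in S}\mid u\in D\}\subseteq \ell^1(G\times S)
\]
has distance at least $\epsilon$ from $0$. By the Hahn--Banach theorem there are $\psi_s\in\ell^\infty(G)$ such that $\sum_s\langle su-u,f\psi_s\rangle\geq\epsilon$ for all $u\in D$. Set
\[
\phi=\sum_{s\in S}\big(s^{-1}(f\psi_s)-f\psi_s\big)\in\ell^\infty(G,f).
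\]
By homogeneity, $\langle u,\phi\rangle\geq\epsilon\langle u,f\rangle$ for all finitely supported $u\geq0$ with $\langle u,f\rangle>0$. Take $u=\delta_x+t\delta_{x_0}$, where $f(x_0)>0$, and let $t$ decrease to $0$. This gives $\phi(x)\geq\epsilon f(x)$ for every $x\in G$. An invariant integral $I$ for $f$ then satisfies $0=I(\phi)\geq\epsilon$, a contradiction.
\end{proof}

\section{Uniform averaging and the discrete case}\label{discrete}
In this section $G$ is an abstract group. With the locally compact case in mind, we fix a set $K\subseteq G$ containing $e$. For discrete groups, $K=\{e\}$ will suffice.

Call $X\subseteq G$ \emph{$K$-separated} if the sets $Kx$, for $x\in X$, are pairwise disjoint. Right translates of $K$-separated sets are $K$-separated. Let $\F_K$ be the set of functions $f\colon G\to[0,1]$ such that $f(e)=1$ and $\{x\mid f(x)>0\}$ is $K$-separated.

\begin{proposition}\label{uniform}
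Suppose that every $f\in\F_K$ has an invariant integral. Then for every finite $S\subseteq G$ and $\epsilon>0$ there is $N\in\N$ such that each $f\in\F_K$ admits a function $u\geq0$ satisfying \eqref{uniformconds}.
\end{proposition}
\begin{proof}
If not, then for each $n$ there is $f_n\in\F_K$ for which \eqref{uniformconds} has no solution with $N=n$. Let $\omega$ be a free ultrafilter on $\N$ and put $f(x)=\lim_\omega f_n(x)$. Then $f(e)=1$. If $x\neq y$ and $f(x),f(y)>0$, then $f_n(x),f_n(y)>0$ for some $n$, so that $Kx\cap Ky=\varnothing$. Hence $f\in\F_K$.

Let $u$ be given by Lemma \ref{day} applied to $f$. Since $u$ is finitely supported,
\[
\lim_\omega\langle u,f_n\rangle=1\quad\text{and}\quad \lim_\omega\sum_{s\in S}\langle|su-u|,f_n\rangle<\epsilon.
\]
We can therefore choose $n\geq\max(|\supp u|,2\|u\|_1)$ such that
\[
\langle u,f_n\rangle\geq \frac12\quad\text{and}\quad \sum_{s\in S}\langle|su-u|,f_n\rangle<\epsilon\langle u,f_n\rangle.
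\]
Then $u/\langle u,f_n\rangle$ solves \eqref{uniformconds} for $f_n$ with $N=n$. This contradicts the choice of $f_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniformthm}]
Combine Lemma \ref{functional} with Proposition \ref{uniform} for $K=\{e\}$.
\end{proof}

Let $S\subseteq G$ be finite. An \emph{$S$-tree of height at most $n$} is a finite set $T\subseteq G$ containing $e$, together with a map $\pi\colon T\setminus\{e\}\to T$, such that $y\in S\pi(y)$ for all $y\neq e$ and every $y\in T$ is sent to $e$ by some number $d(y)\leq n$ of iterations of $\pi$. The \emph{descendants} of $x\in T$ are the points sent to $x$ by an iterate of $\pi$, including $x$ itself.

\begin{proposition}\label{trees}
Suppose that every $f\in\F_K$ has an invariant integral. Let $S$, $\epsilon$ and $N$ be as in Proposition \ref{uniform}. Then every $K$-separated $S$-tree $T$ of height at most $n$ satisfies
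\[
|T|\leq \frac{N}{\epsilon}(1+2\epsilon)^{n+1}.
\]
\end{proposition}
\begin{proof}
Put $\lambda=1+2\epsilon$. For $x\in T$ let $m(x)$ be the number of descendants of $x$. Define
\[
h(x)=\lambda^{d(x)}m(x)\quad\text{for }x\in T,\qquad h(x)=0\quad\text{for }x\notin T.
\]
For $x\in T$ we have $m(x)=1+\sum_{\pi(y)=x}m(y)$, and $d(y)=d(x)+1$ whenever $\pi(y)=x$. Multiplying the first identity by $\lambda^{d(x)+1}$, we get
\begin{equation}\label{expansion}
\lambda h(x)\leq\sum_{\pi(y)=x}h(y)+\lambda^{n+1}.
\end{equation}
This inequality is trivially true for $x\notin T$ as well.

Let $M=h(x_0)$ be the maximum of $h$, so that $M\geq h(e)=|T|$. The function $f(x)=h(xx_0)/M$ belongs to $\F_K$. Choose $u_0\geq 0$ satisfying \eqref{uniformconds} for $f$, and put $u(x)=u_0(xx_0^{-1})$. Right translations commute with left translations, so
\begin{equation}\label{translated}
\|u\|_1\leq N,\qquad\langle u,h\rangle=M,\qquad\sum_{s\in S}\langle|su-u|,h\rangle<\epsilon M.
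\end{equation}
If $y\in T\setminus\{e\}$, then $\pi(y)=s^{-1}y$ for some $s\in S$. Hence
\[
u(\pi(y))\leq u(y)+\sum_{s\in S}|su-u|(y).
\]
Multiply \eqref{expansion} by $u(x)$ and sum over $x\in G$. Using the last inequality and \eqref{translated}, we find that
\[
\lambda M\leq\sum_{y\in T\setminus\{e\}}u(\pi(y))h(y)+N\lambda^{n+1}\leq(1+\epsilon)M+N\lambda^{n+1}.
\]
Therefore $\epsilon|T|\leq\epsilon M\leq N\lambda^{n+1}$.
\end{proof}

\begin{corollary}\label{discretecase}
Let $G$ be a discrete group such that every $f\colon G\to[0,1]$ with $f(e)=1$ has an invariant integral. Then $G$ has subexponential growth. In particular, Theorem \ref{mainthm} holds for discrete groups.
\end{corollary}
\begin{proof}
Let $S$ be a finite set containing $e$. For $y\in S^n\setminus\{e\}$, choose a shortest expression of $y$ as a product of elements of $S$ and obtain $\pi(y)$ by deleting the first letter. This makes $S^n$ an $S$-tree of height at most $n$. Proposition \ref{trees} with $K=\{e\}$ gives $\limsup_n|S^n|^{1/n}\leq1+2\epsilon$ for every $\epsilon>0$. The last assertion now follows from Lemma \ref{functional} and Proposition \ref{easyimplication}.
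\end{proof}

\begin{remark}\label{lyonsremark}
The weights $h$ are finite counterparts of flows studied by Lyons, and his results give a second route to Corollary \ref{discretecase}. Let $S$ be a finite symmetric generating set of $G$ and let $1<\lambda<\lim_n|S^n|^{1/n}$. By \cite{lyons}, the Cayley graph has a geodesic spanning tree whose branching number is the growth rate. This tree therefore carries a nonzero function $\theta\geq0$ such that $\theta(x)=\sum_{\pi(y)=x}\theta(y)$ and $f(x)=\lambda^{d(x)}\theta(x)$ is bounded. Let $f_s$ be the restriction of $f$ to $\{y\mid\pi(y)=s^{-1}y\}$. Then $\sum_sf_s\leq f$ and $\sum_ss^{-1}f_s=\lambda f$, so $f$ has no invariant integral. Nothing prevents the nonzero values of $f$ from accumulating at $0$. This is why the argument does not yield a paradoxical set.
\end{remark}

\section{Locally compact groups}\label{general}
Let $G$ be a locally compact group with left Haar measure $\mu$. We normalize the modular function by $\mu(Bg)=\Delta(g)\mu(B)$. To use the previous section, we must obtain integrals for the functions in $\F_K$, which are in general discontinuous.

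\begin{lemma}\label{smoothing}
Suppose that $G$ has the fixed-point property for cones. Let $K$ be a compact neighbourhood of $e$ and let $f\in\F_K$. Then there is a positive linear functional $I$ on $\ell^\infty(G,f)$ such that $I(f)=1$ and $I(g\phi)=\Delta(g)I(\phi)$ for all $g$ and $\phi$.
\end{lemma}
\begin{proof}
Let $X=\{x\mid f(x)>0\}$ and let $\nu$ be a right Haar measure. If $L\subseteq G$ is compact and $z\in G$, then the sets $Kx$, for $x\in X\cap Lz$, are disjoint subsets of $KLz$. Hence $|X\cap Lz|\leq\nu(KL)/\nu(K)$, independently of $z$. Each $\phi\in\ell^\infty(G,f)$ vanishes outside finitely many left translates of $X$. It follows that, for $\rho\in C_c(G)$,
\[
(\rho*\phi)(z)=\sum_{x\in G}\rho(zx^{-1})\phi(x)
\]
defines a bounded continuous function. Writing $\rho^g(z)=\rho(zg^{-1})$, we have
\begin{equation}\label{convolution}
g(\rho*\phi)=(g\rho)*\phi,\qquad\rho*(g\phi)=\rho^g*\phi.
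\end{equation}

Let $E$ be the span of the functions $\rho*\phi$. Fix a nonnegative $\rho_0\in C_c(G)$ with $\rho_0(e)>0$, and put $F=\rho_0*f$. We check the hypotheses of Lemma \ref{functional}. If $|\phi|\leq\sum_ig_if$, then
\[
|\rho*\phi|\leq\Big(\sum_i|\rho|^{g_i}\Big)*f.
\]
Every element of $C_c(G)$ is bounded by a finite sum of translates of $\rho_0$, so (a) follows from \eqref{convolution}. For (b), choose a nonnegative $\rho_1\in C_c(G)$ equal to $1$ on $K\supp\rho$. For $g\in K$ we have
\[
|g(\rho*\phi)-\rho*\phi|\leq\|g\rho-\rho\|_\infty\,(\rho_1*|\phi|),
\]
and $\|g\rho-\rho\|_\infty\to0$ as $g\to e$. Thus $E$ has a positive invariant functional $J$ with $J(F)=1$.

For $\phi\geq0$, the functional $\rho\mapsto J(\rho*\phi)$ on $C_c(G)$ is positive and left invariant. By the uniqueness of Haar measure, there is a number $I(\phi)\geq0$ such that
\[
J(\rho*\phi)=I(\phi)\int\rho\,d\mu\qquad(\rho\in C_c(G)).
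\]
The map $I$ extends to a positive linear functional on $\ell^\infty(G,f)$, and $I(f)>0$ because $J(F)=1$. Since $\int\rho^g\,d\mu=\Delta(g)\int\rho\,d\mu$, the second identity in \eqref{convolution} gives $I(g\phi)=\Delta(g)I(\phi)$. Dividing by $I(f)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The implication (ii)$\Rightarrow$(i) is Proposition \ref{easyimplication}. Assume (i).

We show first that $G$ is unimodular. Suppose that $\Delta(s)>1$ for some $s$. Choose a compact neighbourhood $K$ of $e$ on which $\Delta(s)^{-1/2}<\Delta<\Delta(s)^{1/2}$. The set $\{s^n\mid n\geq0\}$ is then $K$-separated, and its characteristic function $f$ satisfies $sf\leq f$. Lemma \ref{smoothing} yields $\Delta(s)=I(sf)\leq I(f)=1$, a contradiction.

Now let $K$ be any compact symmetric neighbourhood of $e$. By Lemma \ref{smoothing} and unimodularity, every $f\in\F_K$ has an invariant integral. Choose a finite set $S$ such that $K^4\subseteq KS$. Put $T_0=\{e\}$. Given $T_n$, let $T_{n+1}$ be maximal among the $K$-separated sets $T$ with
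\[
T_n\subseteq T\subseteq T_n\cup ST_n.
\]
For each $y\in T_{n+1}\setminus T_n$ choose $\pi(y)\in T_n$ with $y\in S\pi(y)$. In this way $T_n$ becomes a $K$-separated $S$-tree of height at most $n$.

By maximality, $ST_n\subseteq K^2T_{n+1}$. We claim that $K^n\subseteq K^3T_n$. This is clear for $n=0$, and if it holds for $n$ then
\[
K^{n+1}\subseteq K^4T_n\subseteq KST_n\subseteq K^3T_{n+1}.
\]
Since $G$ is unimodular, it follows that $\mu(K^n)\leq\mu(K^3)|T_n|$. By Proposition \ref{trees},
\[
\limsup_n\mu(K^n)^{1/n}\leq1+2\epsilon
\]
for every $\epsilon>0$. Every compact neighbourhood of $e$ lies in a symmetric one, so $G$ has subexponential growth.
\end{proof}

\begin{corollary}
If two locally compact groups have the fixed-point property for cones, then so does their product. Among finitely generated groups, the property is invariant under quasi-isometry.
\end{corollary}
\begin{proof}
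Both statements hold for subexponential growth.
\end{proof}

\section{Convex hulls of orbits and invariant traces}\label{traces}
From now on $G$ is discrete, and $\co(Gf)$ denotes the convex hull of the translates of $f$. For a C*-algebra $A$, let $\T(A)$ be the cone of lower semicontinuous traces $A_+\to[0,\infty]$. As in \cite{ers, nrs}, these need not be densely finite.

\begin{theorem}\label{equivalences}
For a discrete group $G$, the following are equivalent:
\begin{enumerate}[(i)]
\item
$G$ has subexponential growth.
\item
Every nonzero $f\in\ell^\infty(G)_+$ has an invariant integral.
\item
If $f\in\ell^\infty(G)_+$ is nonzero, $h_1,h_2\in\co(Gf)$, and $h_1\geq\lambda h_2$, then $\lambda\leq1$.
\item
Whenever $G$ acts on a unital C*-algebra $A$, and $p\in A$ is a projection with $\tau(p)>0$ for some tracial state $\tau$, there is a $G$-invariant $\sigma\in\T(A)$ with $\sigma(p)=1$.
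\end{enumerate}
\end{theorem}

Condition (iii) is known as the translate property. Its equivalence with (ii) is due to Monod (\cite{monod}), building on \cite{rosenblatt73}, and (ii)$\Rightarrow$(iv) is essentially in \cite{rordam}. What is new is that these conditions imply (i). We give all the arguments, since they are short.

\begin{proof}
(i)$\Leftrightarrow$(ii). This follows from Proposition \ref{easyimplication}, Lemma \ref{functional} and Corollary \ref{discretecase}.

(ii)$\Rightarrow$(iii). An invariant integral for $f$ takes the value $1$ on $\co(Gf)$.

(iii)$\Rightarrow$(ii). We first show that $G$ is amenable. Otherwise, by Kesten's theorem (\cite{kesten}), some finite convex combination $P$ of left translations has norm $\|P\|<1$ on $\ell^2(G)$. Choose $\|P\|<r<1$ and put $f=\sum_{n\geq0}r^{-n}P^n\delta_e\in\ell^2(G)$. Then $f\geq r^{-1}Pf$, contrary to (iii).

Now let $f\in\ell^\infty(G)_+$ be nonzero. Separating positive and negative coefficients, we see from (iii) that $\sum_it_ig_if\geq0$ implies $\sum_it_i\geq0$. So $\sum_it_ig_if\mapsto\sum_it_i$ is a well defined positive functional on the span of $Gf$. Every element of $\ell^\infty(G,f)$ is dominated by an element of this span. By the Hahn--Banach theorem, the functional has a positive extension to $\ell^\infty(G,f)$. The positive extensions form a $G$-invariant convex set, which is compact for pointwise convergence. Since $G$ is amenable, one of them is invariant (\cite{day61}).

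(ii)$\Rightarrow$(iv). Denote the action by $\alpha$. For $a\in A_+$ put $\hat a(g)=\tau(\alpha_g^{-1}(a))$. The map $a\mapsto\hat a$ is additive, homogeneous and equivariant, and takes the same value on $x^*x$ and $xx^*$. Let $I$ be an invariant integral for $\hat p$. Set $\sigma_0(a)=I(\hat a)$ if $\hat a\in\ell^\infty(G,\hat p)$, and $\sigma_0(a)=\infty$ otherwise. Then $\sigma_0$ is an invariant trace. By \cite[Lemma 3.1]{ers}, the regularization $\sigma(a)=\sup_{t>0}\sigma_0((a-t)_+)$ of a trace is a lower semicontinuous trace. It is invariant, and $\sigma(p)=\sigma_0(p)=1$.

(iv)$\Rightarrow$(i). Let $R$ be a II$_1$ factor with tracial state $\mathrm{tr}$, and let $G$ act on $A=\ell^\infty(G,R)$ by left translation. For each $\phi\colon G\to[0,1]$ there is a projection $q_\phi\in A$ with $\mathrm{tr}(q_\phi(x))=\phi(x)$ for all $x$. It is unique up to Murray--von Neumann equivalence. If $\phi+\psi\leq1$, then $q_\phi$ and $q_\psi$ can be chosen orthogonal.

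Let $f\colon G\to[0,1]$ satisfy $f(e)=1$. The tracial state $a\mapsto\mathrm{tr}(a(e))$ is $1$ on $q_f$. So (iv) provides an invariant trace $\sigma$ with $\sigma(q_f)=1$. For $\phi\in\ell^\infty(G)_+$ define
\[
I(\phi)=n\sigma(q_{\phi/n})\in[0,\infty],
\]
where $n\geq\|\phi\|_\infty$ is a positive integer. By the preceding paragraph, $I$ is independent of $n$, additive and invariant, and $I(f)=1$. Being additive, it is monotone. Hence it is finite and positively homogeneous on $\ell^\infty(G,f)_+$, and it extends to an invariant integral for $f$. Corollary \ref{discretecase} now gives (i).
\end{proof}

When restricted to commutative C*-algebras, condition (iv) characterizes supramenability (see \cite{kmr}). Rosenblatt's question thus asks whether (iv) can be tested on commutative algebras.

We end by expressing growth through majorization. By \cite[Theorem 4.2]{nrs}, if $a$ and $b$ are positive elements of a C*-algebra $B$, then $a\in\overline{\co\{dbd^*\mid d\in B,\ \|d\|\leq1\}}$ if and only if $\sigma((a-t)_+)\leq\sigma((b-t)_+)$ for all $\sigma\in\T(B)$ and $t\geq0$. In this case $a$ is said to be submajorized by $b$.

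\begin{corollary}
A discrete group $G$ fails to have subexponential growth if and only if it acts on a unital C*-algebra $A$ containing a projection $p$ such that $\tau(p)>0$ for some tracial state $\tau$ of $A$, while $p\oplus p$ is submajorized by $p\oplus0$ in $M_2(A\rtimes_rG)$.
\end{corollary}
\begin{proof}
By the theorem just quoted, $p\oplus p$ is submajorized by $p\oplus0$ if and only if $2\sigma(p)\leq\sigma(p)$ for all $\sigma\in\T(A\rtimes_rG)$. This means that no such $\sigma$ has $\sigma(p)=1$.

Every trace on the crossed product restricts to an invariant trace on $A$. Conversely, let $\sigma\in\T(A)$ be invariant and let $\mathbb E\colon A\rtimes_rG\to A$ be the canonical conditional expectation. If $x$ has Fourier coefficients $x_g$, then $\mathbb E(xx^*)=\sum_gx_gx_g^*$ and $\mathbb E(x^*x)=\sum_g\alpha_g^{-1}(x_g^*x_g)$, with convergence in norm. By lower semicontinuity and invariance, $\sigma\circ\mathbb E$ belongs to $\T(A\rtimes_rG)$, and it extends $\sigma$. The corollary now follows from Theorem \ref{equivalences}.
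\end{proof}

\end{document}
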